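\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\der}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\aabs}[1]{\| #1\|}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Hearing spherical symmetry]{Spectral determination of spherically symmetric wave speeds among all wave speeds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the inverse spectral problem for conformally Euclidean metrics on the three-dimensional ball.
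Every smooth radial wave speed close to a constant is determined by its Neumann spectrum among all smooth wave speeds, up to a M\"obius change of coordinates.
The same holds near $1-\kappa r^2$ for all but countably many $\kappa\in(0,1)$.
The competing speed is not assumed to be symmetric or close to the given one, and the eigenvalues are not labelled by angular degree.
The proof combines the smooth part of the wave trace with sharp Sobolev trace inequalities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We ask whether the spherical symmetry of a body, together with its radial structure, can be heard.
The body is the closed unit ball $B\subset\R^3$ with the metric $c^{-2}e$.
Here~$e$ is Euclidean and the wave speed~$c$ is a smooth positive function on~$B$.
The datum is $\spec(c)$, the list of Neumann eigenvalues of the Laplace--Beltrami operator, repeated according to multiplicity.

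The usual route to this problem goes through the lengths of periodic broken rays, and their linearization is the periodic broken ray transform.
De Hoop and Ilmavirta~\cite[Section~8]{HI} analyzed this transform at a radial speed.
Under their geometric conditions it determines the even part of a perturbation, but it has an infinite dimensional kernel of odd functions.
Thus the linearized problem does not decide whether a radial speed has non-radial isospectral partners.
We show for an open set of radial speeds that the only partners are the isometric ones.

\subsection{The separation condition}

Our reference speeds are $c_\kappa(p)=1-\kappa\abs{p}^2$ with $0\leq\kappa<1$.
The corresponding metric has constant curvature~$-4\kappa$.
Its eigenfunctions can be chosen to be products of radial functions and spherical harmonics of some degree~$\ell$.

\begin{definition}
\label{def:sep}
A number $\kappa\in[0,1)$ satisfies the \emph{separation condition} if no element of $\spec(c_\kappa)$ occurs for two different degrees~$\ell$.
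\end{definition}

The condition holds for $\kappa=0$ and fails for at most countably many~$\kappa$ (lemma~\ref{lma:sep}).
It concerns only the reference speed.
The nearby speeds that we determine may have any coincidences between eigenvalues or between lengths of periodic rays.

\subsection{Results and methods}

The first of the following results is the main one, and the other two are the steps of its proof.

\begin{itemize}
\item
Let~$\kappa$ satisfy the separation condition and let~$c$ be radial and close to~$c_\kappa$.
If~$\tilde c$ is any smooth wave speed with $\spec(\tilde c)=\spec(c)$, then the two metrics differ by a M\"obius transformation of~$B$.
(See theorem~\ref{thm:main}.)
\item
At such a speed~$c$, every smooth radial function is the gradient, with respect to the conformal factor, of a spectral invariant $\sum_j\varphi(\lambda_j)$.
(See theorem~\ref{thm:onto}.)
\item
If a conformal perturbation~$f$ preserves the spectrum, then its pairing with such a gradient is $O(\aabs{f}_{H^1}^2)$.
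No pointwise bound on~$f$ is needed.
(See theorem~\ref{thm:quad}.)
\end{itemize}

The third heat invariant is the Einstein--Hilbert action.
At fixed volume and boundary area it is minimized in the conformal class by~$c_\kappa$, and the minimum is nondegenerate modulo M\"obius maps.
A nearby radial speed is not a critical point.
The second result lets us add a small spectral invariant that makes it one, and the third result shows that the addition does not spoil the minimum.

Periodic rays play no role.
The second result comes from the echo that returns from the boundary to an interior point.
This echo contributes to the wave trace at times when the trace is smooth, and inverting it amounts to solving equations of Volterra type.

\subsection{Background and related results}

The problem is a scalar model for recovering a planet from the frequencies of its free oscillations.
Seismologists know the obstruction described above: to first order, an isolated multiplet does not feel heterogeneity of odd degree~\cite{DT}.

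The closest earlier work is by de Hoop, Ilmavirta and Katsnelson~\cite{HIK}, who later allowed discontinuities~\cite{HIK2}.
They prove that an isospectral one-parameter family of \emph{radial} speeds is constant, assuming the Herglotz condition, a conjugacy condition and a nondegenerate length spectrum.
Their speeds need not be close to any~$c_\kappa$.
Ours must be, but we obtain global uniqueness and ask nothing of the second speed.
Another line of work starts from spectra labelled by~$\ell$ and stays in the radial class; see~\cite{GGHN} and its references.

Recognizing a symmetric object as the extremal of an inequality between spectral invariants goes back to Kac~\cite{Kac}.
Datchev, Hezari and Ventura~\cite{DHV} used this idea for radial potentials, with the spectrum given for a sequence of semiclassical parameters.
Hezari and Zelditch~\cite{HZ} passed from an extremal to nearby objects by showing that ellipses of small eccentricity are spectrally determined.
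Heat invariants give compactness of isospectral sets in a conformal class of a closed three-manifold~\cite{BPY,CY}.
Uniqueness in a general conformal class is false, also on balls of high dimension~\cite{GS}.
We know of no earlier theorem that determines an open set of smooth radial speeds among non-radial ones.

\subsection{Plan of the paper}

Section~\ref{sec:grad} introduces the gradients of spectral invariants.
We analyze the echo in section~\ref{sec:echo} and prove surjectivity in section~\ref{sec:onto}.
Section~\ref{sec:quad} contains the quadratic estimate and depends only on section~\ref{sec:grad}.
The main theorem is stated and proved in section~\ref{sec:main}.

\section{Spectral gradients}
\label{sec:grad}

\subsection{Definitions}

Fix $\kappa\in[0,1)$ and let~$c$ be radial.
We scale the metric so that the boundary is at distance one from the centre, and use normal coordinates at the centre.
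Then the metric on~$B$ is
\[
g=\der r^2+a(r)^2\der\omega^2 ,
\]
and $x=1-r$ is the depth.
The speed~$c_\kappa$ gives the metric~$g_0$ with $a_0(r)=\beta^{-1}\sinh(\beta r)$, where $\beta=2\operatorname{artanh}\sqrt\kappa$.
For $\kappa=0$ this means $a_0(r)=r$.

We extend~$g$ radially to~$\R^3$ so that $g=g_0$ for $r\geq2$, and so that $g\to g_0$ in~$C^\infty$ as $c\to c_\kappa$ in~$C^\infty$.
\emph{From now on~$g$ is radial and lies in a $C^\infty$ neighbourhood of~$g_0$, which we may shrink finitely many times.
All constants are uniform in~$g$.}
The parametrices below are built from ordinary differential equations, and their remainders are bounded by energy estimates or Volterra iteration.
Each bound therefore involves only finitely many derivatives of~$g$.
We assume that the injectivity radius exceeds~$4$ at all points of~$B$.

Let~$e_j$ be a real orthonormal basis of Neumann eigenfunctions, $-\Delta e_j=\lambda_je_j$, and let $k_j=\sqrt{\lambda_j}$.
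If~$v$ is a combination of the~$e_j$ with $k_j\leq\Lambda$ and $\Lambda\geq1$, then elliptic estimates and the Gagliardo--Nirenberg inequality give $\aabs{\nabla^mv}_\infty\leq C\Lambda^{3/2+m}\aabs{v}_2$.
By duality,
\begin{equation}
\label{eq:weyl}
\sum_{k_j\leq\Lambda}\abs{\nabla^me_j(p)}^2\leq C_m\Lambda^{3+2m},\qquad p\in B.
\end{equation}

For a real even function~$h$ we define the radial functions
\begin{equation}
\label{eq:Gamma}
E_h=\sum_jh(k_j)e_j^2,\qquad
\Gamma h=\sum_jh(k_j)\Gamma_j=\tfrac12\Delta E_h-2E_{k^2h},
\end{equation}
where $\Gamma_j=\abs{\nabla e_j}^2-3\lambda_je_j^2$.
If $h(k)=\varphi'(k^2)$, the first variation of $\sum_j\varphi(\lambda_j)$ under $g\mapsto(1+f)^4g$ is formally $2\int_Bf\,\Gamma h$.
We call~$\Gamma$ the \emph{spectral gradient}.

Let~$Y$ be the Hilbert space of even functions with
\[
\aabs{h}_Y^2=\sum_{j=0}^4\int_\R\jap{k}^{10+2j}\abs{h^{(j)}(k)}^2\der k<\infty,
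\]
where $\jap{k}=(1+k^2)^{1/2}$.
Sobolev embedding on dyadic intervals gives
\begin{equation}
\label{eq:symbol}
\abs{h^{(j)}(k)}\leq C\aabs{h}_Y\jap{k}^{-11/2-j},\qquad j\leq3.
\end{equation}
By~\eqref{eq:weyl} the series for~$\Gamma h$ converges uniformly when $h\in Y$.

\subsection{The bulk term}

We write $h(k)=\int_\R\hat h(t)\cos(tk)\der t$ with~$\hat h$ even.
Let~$E^0_h$ be the diagonal of the kernel of $h(\sqrt{-\Delta})$ on $(\R^3,g)$.
We split
\[
\Gamma=\Gamma^0+\Gamma^e,\qquad \Gamma^0h=\tfrac12\Delta E^0_h-2E^0_{k^2h},
\]
and call~$\Gamma^e$ the \emph{echo}.
By finite speed of propagation, $\Gamma^eh$ vanishes at depth~$x$ if $\supp\hat h\subset(-2x,2x)$.

\begin{lemma}
\label{lma:bulk}
If $h\in Y$ and $\supp\hat h\subset[-3,3]$, then
\[
\Big\|\Gamma^0h+\frac1{\pi^2}\int_0^\infty k^4h(k)\der k\Big\|_{C^{11}(B)}\leq C\aabs{\hat h}_{W^{3,1}}.
\]
\end{lemma}

\begin{proof}
Let~$S^0$ be the kernel of $\sin(t\sqrt{-\Delta})/\sqrt{-\Delta}$ on $(\R^3,g)$.
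For $0<t\leq3$ and $p\in B$ it has the Hadamard form~\cite{F}
\begin{equation}
\label{eq:hadamard}
S^0(t,p,q)=\frac{U(p,q)}{4\pi d}\,\delta(t-d)+V(t,p,q)1_{t>d},
\end{equation}
where $d=d(p,q)$, the functions $U>0$ and~$V$ are smooth, and $U(p,p)=1$.
The kernel of $h(\sqrt{-\Delta})$ is $-2\int_0^\infty\hat h'S^0\der t$, so
\[
E^0_h(p)=\frac1{2\pi^2}\int_0^\infty k^2h\,\der k-2\int_0^3\hat h'(t)V(t,p,p)\der t.
\]
Apply this to~$h$ and to~$k^2h$.
\end{proof}

\begin{lemma}
\label{lma:local}
Let~$\theta$ be even, supported in $[-2,2]$, and $\aabs{\theta}_{C^3}\leq1$.
For $\Lambda\geq1$ and $h=\theta(\cdot/\Lambda)$ we have
\[
\Gamma h=-\frac{\Lambda^5}{\pi^2}\int_0^\infty k^4\theta(k)\der k+O\big(\Lambda^5(1+\Lambda x)^{-2}\big).
\]
\end{lemma}

\begin{proof}
If $\Lambda x\leq1$, use~\eqref{eq:weyl}.
Otherwise fix the depth~$x$ and write $h=h_1+h_2$ with $\hat h_1(t)=\chi(t/x)\hat h(t)$, where $\chi\in C_c^\infty(-1,1)$ is even and equals one near zero.
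Every derivative of~$\hat\theta$ is $O(\jap{t}^{-3})$.
Hence $\aabs{\hat h_1}_{W^{3,1}}\leq C\Lambda^3$, and integration by parts gives
\[
\abs{h_2(k)}\leq C(\Lambda x)^{-2}\jap{k/\Lambda}^{-6}.
\]
Thus $\Gamma h_2$ and $\int k^4h_2$ are $O(\Lambda^3x^{-2})$.
At depth~$x$ we have $\Gamma h_1=\Gamma^0h_1$, and lemma~\ref{lma:bulk} finishes the proof.
\end{proof}

\section{The echo}
\label{sec:echo}

In this section we invert~$\Gamma^e$ up to compact errors.
Times $\abs{t}<2$ cover the ball except for its centre, and times near~$2$ cover the centre.

\subsection{Away from the centre}

Fix $x_1\in(0,1)$ and let $x_2=(1+x_1)/2$.
Put $A(x)=a(1-x)$ and
\[
\alpha(x)=\Big(A(x)^2\int_0^1A(sx)^{-2}\der s\Big)^{-1}.
\]
The model for the echo is its value in a Euclidean half-space,
\[
Mh(x)=-\frac1{\pi^2}\int_0^\infty k^4h(k)\int_0^1(1+s^2)\cos(2ksx)\,\der s\,\der k.
\]

\begin{lemma}
\label{lma:structure}
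If $h\in Y$ and $\supp\hat h\subset[-2x_1,2x_1]$, then on $[0,x_2]$
\begin{equation}
\label{eq:structure}
\Gamma^eh=\alpha Mh+\im\int_1^\infty e^{2ikx}b(x,k)h(k)\der k+\mathcal Sh.
\end{equation}
Here $\aabs{\mathcal Sh}_{C^7}\leq C\aabs{h}_Y$, and~$b$ is independent of~$h$ and satisfies
\begin{equation}
\label{eq:b}
\abs{\partial_x^n(x\partial_x)^j(k\partial_k)^lb}\leq C_{njl}\frac{k^{3+n}}{1+kx}.
\end{equation}
\end{lemma}

The proof uses complex angular momentum, as in the Watson transform of wave theory, to avoid glancing rays.

\begin{proof}
By mollification, with~$x_1$ slightly enlarged, we may assume that~$\hat h$ is smooth.

\emph{Step 1: separation of variables.}
Extend~$A$ from $[-1,x_2]$ to a smooth positive function on~$\R$ that is constant for $\abs{x}\geq2$.
For $L\geq-1/4$ consider
\[
P_L=-A^{-2}\partial_xA^2\partial_x+LA^{-2}
\]
in $L^2(A^2\der x)$.
Let~$F(L)$ be the value at $(x,x)$ of the kernel of $h(\sqrt{P_L})$ on $[0,\infty)$ with the Neumann condition, minus the same value on~$\R$.
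This makes sense because~$h$ is an entire function of~$k^2$.

The difference between the Neumann wave and the free wave has zero Cauchy data, and its Neumann data come from the free wave.
By finite speed of propagation, up to time~$2x_1$ it depends only on the coefficients along paths of length at most~$2x_1$ that join the two points and touch the boundary.
It vanishes if there is no such path.
When the two points have equal depth, these paths stay in $\abs{x}\leq x_1$.
Therefore
\begin{equation}
\label{eq:sum}
E_h-E^0_h=\frac1{4\pi}\sum_{\ell\geq0}(2\ell+1)F(\ell(\ell+1)).
\end{equation}

\emph{Step 2: from the sum to an integral.}
We have $F(\nu^2-\frac14)=\int\check F(\vartheta)\cos(\nu\vartheta)\der\vartheta$.
Here~$\check F$ is the analogous smooth difference of kernels between $(x,0)$ and $(x,\vartheta)$, for the operator obtained by substituting $-\partial_\vartheta^2-\frac14$ for~$L$, with $\vartheta\in\R$.
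Its waves travel in the metric $\der x^2+A^2\der\vartheta^2$.

We claim that $\supp\check F\subset[-\pi,\pi]$.
Cut a path as above where it touches the boundary, and interchange the two pieces by a translation in~$\vartheta$.
We obtain a path in an equatorial plane of $(\R^3,g)$ which has both ends on~$\partial B$ and turns by the angle~$\vartheta$ around the centre.
If $\abs{\vartheta}\geq\pi$, it meets the ray opposite to its initial point at some radius $s<2$.
Geodesics through the centre are minimizing in this range, so its length is at least $(1+s)+\abs{1-s}\geq2$.
This proves the claim.

As distributions,
\begin{align*}
\sum_{\ell\geq0}(2\ell+1)\cos((\ell+\tfrac12)\vartheta)&=\partial_\vartheta\,\mathrm{p.v.}\frac1{\sin(\vartheta/2)},\\
\int_0^\infty2\nu\cos(\nu\vartheta)\der\nu&=\partial_\vartheta\,\mathrm{p.v.}\frac2\vartheta .
\end{align*}
The difference is smooth on $(-2\pi,2\pi)$.
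Cutting it off outside $[-\pi,\pi]$ and taking the Fourier transform gives
\begin{equation}
\label{eq:poisson}
\sum_{\ell\geq0}(2\ell+1)F(\ell(\ell+1))=\int_0^\infty F(L)\der L+\int_{-1/4}^\infty F(L)\der W(L),
\end{equation}
where~$W$ is a fixed signed measure with $\int\jap{L}^n\der\abs{W}<\infty$ for all~$n$.

\emph{Step 3: Green's functions.}
For $\im k^2>0$ let~$v_\pm$ solve $P_Lv=k^2v$ and decay at~$\pm\infty$, and put $m_\pm=\mp v_\pm'/v_\pm$.
If $v_+(0)=1$, the two kernels of $(P_L-k^2)^{-1}$ differ by $\varkappa\, v_+(x)v_+(y)$, where
\[
\varkappa=A(0)^{-2}\Big(\frac1{m_+(0)}-\frac1{m_+(0)+m_-(0)}\Big).
\]
Applying $\frac12\Delta-2k^2$ on the diagonal gives
\[
\gamma(x,k,L)=\varkappa\,(m_+^2+LA^{-2}-3k^2)\exp\Big(-2\int_0^xm_+\Big).
\]
By Stone's formula and~\eqref{eq:sum}, the positive spectrum contributes to~$\Gamma^eh$ the quantity
\begin{equation}
\label{eq:stone}
\frac1{2\pi^2}\int_0^\infty h(k)\,k\im\gamma(x,k+i0,L)\,\der k,
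\end{equation}
integrated in~$L$ as on the right of~\eqref{eq:poisson}.

Write $L=k^2\zeta$.
Let $\zeta_0=\frac12\min A^2$ and $\zeta_1=2\max A^2$, and let~$\mathcal C$ be the semicircle from~$0$ to~$\zeta_1$ in the lower half-plane.
For $\zeta\in\mathcal C\cup[-\zeta_0,\zeta_0]$ let
\[
z(x,\zeta)=(\zeta A(x)^{-2}-1)^{1/2},\qquad \re z\geq0,\quad\im z\leq0.
\]
This function does not vanish, and $z(x,0)=-i$.
So there are no turning points, and the WKB expansion of~$v_\pm$ as $k\to+\infty$ holds to every order~\cite[Chapter~10]{O}.
Indeed, it is exact where~$A$ is constant, and the Volterra equation for the remainder has a bounded kernel since $\re z\geq0$.
A derivative of the remainder in $x$, $\zeta$ or~$k$ costs a fixed power of~$k$, so the expansion may be differentiated.
We have $m_\pm=kz+O(1)$, and the leading amplitude of~$v_+^2$ is a multiple of $(A^2z)^{-1}$.
For $k\geq k_0$, with a uniform $k_0\geq1$, this gives
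\begin{equation}
\label{eq:wkb}
\gamma=k\,e^{2ikx}e^{-2kx\sigma(x,\zeta)}\big(\gamma_0(x,\zeta)+k^{-1}\gamma_1(x,\zeta,k)\big),
\end{equation}
where
\[
\sigma=\int_0^1(z(sx,\zeta)+i)\der s,\qquad\gamma_0=\frac{z^2-1}{A^2z},
\]
and~$\gamma_1$ remains bounded under $\partial_x$, $\partial_\zeta$ and $k\partial_k$.

\emph{Step 4: the integral against~$W$.}
Split~$h$ by a smooth cutoff at $k^2\sim C\jap{L}$ with~$C$ large.
By elliptic regularity the low part, including any negative spectrum, has $C^7$ norm at most a power of~$\jap{L}$ times $\aabs{\hat h}_{L^1}$.
It goes into~$\mathcal S$.
On the high part $\abs{\zeta}\leq\zeta_0$ and~\eqref{eq:wkb} applies.
There $k\sigma(x,L/k^2)$ is imaginary, and its derivatives by $\partial_x$ and $k\partial_k$ are $O(\jap{L})$.
After integration against~$W$, the contribution to~$b$ is $O(k^2)$ with all these derivatives.
This implies~\eqref{eq:b}, as $x\leq1$.

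\emph{Step 5: the integral against~$\der L$.}
Split~$h$ by a smooth cutoff at $k\sim k_0$.
The low part involves only bounded~$L$ and goes into~$\mathcal S$, as does the low part of~$\alpha Mh$.
Values $L>\zeta_1k^2$ do not contribute to~\eqref{eq:stone}, because~$k^2$ is then below the spectrum.
When $\im k^2>0$, both resolvents are holomorphic in~$L$ on $\im L\leq0$.
We may therefore move the segment $[0,\zeta_1k^2]$ to $k^2\mathcal C$ before taking the boundary value.
This is done first for compactly supported pieces of~$h$, which are then summed.
The kernel against which~$h(k)$ is integrated becomes
\[
\frac{k^4}{2\pi^2}\im\Big(e^{2ikx}\big(n_0(x,kx)+k^{-1}n_1(x,kx,k)\big)\Big),
\quad
n_j=\int_{\mathcal C}e^{-2\xi\sigma}\gamma_j\,\der\zeta ,
\]
where $\xi$ denotes the second argument of~$n_j$.

On~$\mathcal C$ we have $\re\sigma\geq C^{-1}\abs{\zeta}$ and $\abs{\partial_x^n\sigma}\leq C_n\abs{\zeta}$.
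Hence such an integral is a symbol of order~$-1$ in $\xi\geq0$, smoothly in~$x$.
It has order~$-2$ if the amplitude vanishes at $\zeta=0$.
In particular, the term with~$n_1$ satisfies~\eqref{eq:b}.

At $\zeta=0$ we have $\gamma_0=-4\alpha\,\partial_\zeta\sigma$, and $e^{-2\xi\sigma}\partial_\zeta\sigma$ can be integrated exactly.
So $n_0=-2\alpha(x)/\xi$ for large~$\xi$, modulo order~$-2$.
Since $\alpha(0)=1$, the difference $n_0(x,\xi)-\alpha(x)n_0(0,\xi)$ is~$x$ times a symbol of order~$-2$.
As $k^4x=k^3\xi$, this difference also contributes a term satisfying~\eqref{eq:b}.

Finally, the substitution $z=z(0,\zeta)$ gives
\[
\im\big(e^{2i\xi}n_0(0,\xi)\big)=\im\int_{-i}^02(z^2-1)e^{-2\xi z}\der z=-2\int_0^1(1+s^2)\cos(2\xi s)\der s.
\]
The remaining term is therefore~$\alpha Mh$.
\end{proof}

Let~$X^m$ be the Hilbert space of functions~$\psi$ on $[0,\infty)$ that vanish for $x\geq x_1$ and satisfy $(x\partial_x)^j\psi\in H^1(0,\infty)$ for $j\leq m$.
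We regard them as radial functions on~$B$.
By Hardy's inequality, dilation and mollification, the smooth functions that are constant near~$0$ and vanish near~$x_1$ are dense in~$X^m$.

\begin{lemma}
\label{lma:outer}
There is a uniformly bounded linear map $Q_1\colon X^5\to Y$ with $\supp\widehat{Q_1\psi}\subset[-2x_1,2x_1]$ such that $\Gamma^eQ_1-1$ maps the unit ball of~$X^5$ into a compact subset of~$X^5$ independent of~$g$.
\end{lemma}

\begin{proof}
With $E(x)=-\hat h'(2x)/(4\pi x)$ we have
\[
Mh=\tfrac12E''+\tfrac1{2x}(xE)''=E''+E'/x.
\]
Suppose that $\phi\in X^5$ and $\int x\phi\,\der x=0$.
Define~$E$ by
\[
E'(x)=x\int_0^1s\phi(sx)\der s,\qquad E(x_1)=0.
\]
Then~$E$ vanishes for $x\geq x_1$, so it determines an even~$\hat h$ supported in $[-2x_1,2x_1]$ with $Mh=\phi$.
Minkowski's inequality gives $E''\in X^5$.
Thus $(xE)'''=(x\partial_x+3)E''\in X^4$, while $xE$ and $(xE)''$ vanish at zero.
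It follows that $(t\partial_t)^j\hat h^{(4)}\in H^1(\R)$ for $j\leq4$.
By Plancherel's theorem and the compact support of~$\hat h$, we get $\aabs{h}_Y\leq C\aabs{\phi}_{X^5}$.

Define $Q_1\psi=h$ by taking for~$\phi$ the function $\psi/\alpha$, minus the multiple of a fixed bump function that makes $\int x\phi\,\der x=0$.
The error $\Gamma^eh-\psi$ vanishes for $x\geq x_1$.
On $[0,x_2]$ it is the integral in~\eqref{eq:structure} plus a function bounded in~$C^7$.

Apply $(x\partial_x)^j$ or $\partial_x(x\partial_x)^j$ with $j\leq5$ to that integral.
Up to four factors $x\partial_x$ can be integrated by parts, because $x\partial_xe^{2ikx}=k\partial_ke^{2ikx}$.
The fifth costs a factor $1+kx$, and~$\partial_x$ costs a factor~$k$.
By~\eqref{eq:b} the result is bounded pointwise by
\[
C\sum_{l\leq4}\int_1^\infty k^4\abs{(k\partial_k)^lh}\,\der k.
\]
Now cut the integral smoothly at $k\sim\Lambda$.
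The high part has norm $O(\Lambda^{-1/2}\aabs{h}_Y)$, and the low part is bounded in~$C^7$ for each~$\Lambda$.
The set of all errors, for all~$g$ and all $\aabs{\psi}\leq1$, is therefore totally bounded.
\end{proof}

\subsection{Near the centre}

For $\rho>0$ let~$Z$ be the space of radial functions in $H^{10}(\R^3)$ supported in $r\leq\rho$.
Recall that the $H^m(\R^3)$ norm of a radial function~$\psi$ is equivalent to the $H^m(\R)$ norm of the odd function~$r\psi$.

\begin{lemma}
\label{lma:centre}
There are $\rho\in(0,1/10)$, independent of~$g$, and a uniformly bounded linear map $Q_2\colon Z\to Y$ such that
\[
\aabs{\Gamma Q_2\psi-\psi}_{H^{11}(\{r<\rho\})}+\aabs{\Gamma Q_2\psi-\psi}_{C^7(B)}\leq C\aabs{\psi}_Z.
\]
\end{lemma}

\begin{proof}
Let~$S$ be the Neumann analogue of~$S^0$, and extend both by zero to $t<0$.
Green's formula gives
\[
(S-S^0)(\cdot,p,p)=-\int_{\partial B}S(\cdot,p,\omega)*\partial_\nu S^0(\cdot,\omega,p)\,\der\omega,
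\]
with convolution in time, the outer normal~$\nu$ and the Riemannian area element.

Let $\abs{p}\leq2\rho$ and $t\leq2+4\rho$.
Then each factor is needed only up to time $1+6\rho$.
For small~$\rho$ the front from~$p$ has by then met the boundary once, almost normally, and the reflected front has no caustics.
In this range~$S$ is the sum of~\eqref{eq:hadamard} and a reflected progressing wave; see~\cite[Section~17.4]{Hor} for the construction.
The Neumann condition makes the two leading amplitudes equal on~$\partial B$.
Thus both factors have expansions in successive primitives of $\delta'(t-d(p,\omega))$, with remainders as smooth as we wish.
The first starts with a positive multiple of~$\delta$ and the second with a negative multiple of~$\delta'$.

Suppose that $\hat h|_{t>0}$ is supported in $\abs{t-2}\leq4\rho$.
Convolving the expansions and using~\eqref{eq:Gamma}, we find
\[
\Gamma^eh(p)=\sum_{j=0}^{N}\int_{S^2}A_j(p,\omega)\hat h^{(4-j)}(2d(p,\omega))\der\omega
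\]
up to a term bounded in~$C^{11}$ by $C\aabs{\hat h}_{W^{3,1}}$.
Derivatives of negative order are primitives that vanish for large~$t$.
The two terms of~\eqref{eq:Gamma} contribute equally to~$A_0$, and $A_0>0$.

The functions~$A_j$ and~$d$ are smooth and invariant under simultaneous rotation of $p$ and~$\omega$.
By Whitney's theorem on even functions they are smooth functions of~$r^2$ and $y=p\cdot\omega$.
We have $1-d=\pm r$ at $y=\pm r$, and $\partial_yd=-1$ at $p=0$.
So for small~$\rho$ we can use $s=1-d$ as the variable of integration, and
\[
r\,\Gamma^eh(r)=\sum_{j=0}^N\int_{-r}^rB_j(r^2,s)\hat h^{(4-j)}(2-2s)\der s
\]
up to the same kind of term.
The~$B_j$ are smooth and $B_0>0$.

Given $\psi\in Z$, define the even function
\[
\phi(r)=\frac{(r\psi)'}{B_0(r^2,r)+B_0(r^2,-r)}\in H^9(\R).
\]
For $t>0$ let~$\hat h$ be a fourth primitive of $\phi(1-t/2)$, multiplied by a fixed cutoff that equals one on $\abs{t-2}\leq3\rho$ and is supported in $\abs{t-2}\leq4\rho$.
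Put $Q_2\psi=h$.
Then $\hat h\in H^{13}$, so $h\in Y$, and $\hat h^{(4)}(2-2s)-\phi(s)$ is smooth.

Differentiating the formula for $r\Gamma^eh$ shows that $(r\Gamma^eh)'-(r\psi)'$ is bounded in $H^{10}(-2\rho,2\rho)$.
With lemma~\ref{lma:bulk} this gives the $H^{11}$ estimate.
Moreover $\abs{h(k)}\leq C\jap{k}^{-13}\aabs{\psi}_Z$, so~\eqref{eq:weyl} bounds~$\Gamma h$ in~$C^7(B)$.
Since $Z\subset C^7$, the proof is complete.
\end{proof}

\section{Surjectivity of the spectral gradient}
\label{sec:onto}

The previous section leaves a finite dimensional obstruction.
We remove it at the metric~$g_0$, and this is the only place where the separation condition is used.

\subsection{Constant curvature}

The Euclidean part of the next lemma is known~\cite{HS}.
In three dimensions it has a short proof.

\begin{lemma}
\label{lma:sep}
The separation condition holds for $\kappa=0$ and for all but countably many $\kappa\in(0,1)$.
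\end{lemma}

\begin{proof}
Let $\kappa=0$.
The eigenvalue zero occurs only for $\ell=0$.
The positive frequencies of degree~$\ell$ are the zeros of the derivative of the spherical Bessel function, $j_\ell'(k)=\re(e^{ik}R_\ell(k))$.
Here~$R_\ell$ is a polynomial in~$1/k$ over $\mathbb Q(i)$, and it has no positive zeros by the Wronskian identity.
A zero of~$j_\ell'$ satisfies $e^{2ik}=-\overline{R_\ell}/R_\ell$.
These rational functions are different for different~$\ell$, since
\[
\overline{R_\ell}/R_\ell=(-1)^\ell\big(1-i(\ell(\ell+1)+2)k^{-1}+O(k^{-2})\big).
\]
At a common zero for two degrees, both~$k$ and~$e^{2ik}$ would thus be algebraic.
This contradicts the Hermite--Lindemann theorem.

For fixed~$\ell$ the eigenvalues of the radial problem are simple, and hence analytic in $\kappa\in(-1,1)$.
Two of them with different degrees differ at $\kappa=0$, so they agree only on a discrete set.
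\end{proof}

From now on~$\rho$ is as in lemma~\ref{lma:centre} and $x_1=1-\rho/2$.
Let $X=X^5\oplus Z$ and $\Sigma(\psi_1,\psi_2)=\psi_1+\psi_2$.
Fix a radial cutoff~$\chi$ supported in $r<\rho$ and equal to one for $r\leq3\rho/4$.
For radial~$\psi$ put $\iota\psi=((1-\chi)\psi,\chi\psi)$, so that $\Sigma\iota\psi=\psi$.

\begin{lemma}
\label{lma:dense}
Assume the separation condition and let $g=g_0$.
For every smooth radial~$\psi$ there are even functions $h_n\in C_c^\infty(\R)$ with $\iota(\Gamma h_n-\psi)\to0$ in~$X$.
\end{lemma}

\begin{proof}
Call~$\psi$ attainable if the claim holds for it.
Let~$E$ be smooth, radial and supported in the interior of~$B$, and put $\phi(d)=E(d/2)$.
Choose an even $\hat\eta\in C_c^\infty(-2,2)$ with $\hat\eta'=-2\pi a_0\phi$, and let $h(k)=\eta(\sqrt{k^2-\beta^2})$.
The sine propagator of $-\Delta-\beta^2$ on $(\R^3,g_0)$ is $\delta(t-d)/(4\pi a_0(d))$.
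So the kernel of $h(\sqrt{-\Delta})$ on this space is $\phi(d(p,q))$.

For $\omega\in\partial B$ we have $d(p,\omega)+d(\omega,-p)\geq d(\omega,-\omega)=2$.
The Neumann kernel therefore agrees with the free one at $(p,-p)$.
If~$e_j$ has degree~$\ell_j$, this says that $\sum_j(-1)^{\ell_j}h(k_j)e_j^2=E$.
The same argument applies to~$k^2h$.
Using $a_0(2r)=2a_0a_0'$, we obtain
\[
\sum_j(-1)^{\ell_j}h(k_j)\Gamma_j=\tfrac12\Delta E+2(\Delta\phi)(2r)=\frac{(a_0^2a_0'E')'}{a_0^2a_0'}.
\]
The series converges in~$C^\infty(B)$.
By the separation condition the sign depends only on~$k_j$, so each partial sum over $k_j\leq\Lambda$ lies in $\Gamma(C_c^\infty)$.
Hence every radial~$\psi$ supported in the interior with $\int_Ba_0'\psi=0$ is attainable.

If~$\psi$ is smooth and vanishes on~$\partial B$, cutting it off at depth~$\delta$ changes~$\iota\psi$ by $O(\delta^{1/2})$ in~$X$.
The change in $\int_Ba_0'\psi$ can be corrected with a small multiple of a bump function.
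So~$\psi$ is attainable whenever the two numbers $\int_Ba_0'\psi$ and $\int_{\partial B}\psi$ vanish.

It remains to realize all values of this pair.
The field $a_0\partial_r$ has covariant derivative $a_0'g_0$, and its Rellich identity reads
\[
\int_Ba_0'\Gamma_j=a_0(1)\int_{\partial B}(\abs{\nabla e_j}^2-\lambda_je_j^2).
\]
Put $\mu_j=\ell_j(\ell_j+1)/a_0(1)^2$.
The pair belonging to the eigenspace of~$\lambda_j$ is a nonzero multiple of $(a_0(1)(\mu_j-\lambda_j),\mu_j-3\lambda_j)$.
A positive eigenvalue of degree zero and an eigenvalue of degree one give independent vectors.
\end{proof}

\subsection{Nearby metrics}

\begin{theorem}
\label{thm:onto}
Assume the separation condition.
For all radial~$g$ in a neighbourhood of~$g_0$ and every smooth radial~$\psi$ there is $h\in Y$ with
\[
\Gamma h=\psi,\qquad\aabs{h}_Y\leq C\aabs{\psi}_{C^{11}(B)}.
\]
\end{theorem}

\begin{proof}
Put $Q(\psi_1,\psi_2)=Q_1\psi_1+Q_2\psi_2$.
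The map~$\iota$ sends any set that is bounded in both $C^7(B)$ and $H^{11}(\{r<\rho\})$ to a precompact subset of~$X$.
Lemmas~\ref{lma:bulk}, \ref{lma:outer} and~\ref{lma:centre} thus give
\[
\Gamma Q=\Sigma(1+T),
\]
where $T\colon X\to X$ is linear and maps the unit ball into a compact set independent of~$g$.
Choose a finite dimensional subspace $V\subset X$ of pairs of smooth functions, with orthogonal projection~$\Pi$, so that $\aabs{(1-\Pi)T}\leq1/4$ for all~$g$.

Apply lemma~\ref{lma:dense} to~$\Sigma v$ for~$v$ in a basis of~$V$.
We obtain a linear map $G\colon V\to C_c^\infty(\R)$ for which $N=\iota(\Gamma G-\Sigma)$ is as small as we like when $g=g_0$.
For fixed $h\in C_c^\infty(\R)$ the function~$\Gamma h$ depends continuously on~$g$ in~$C^\infty(B)$, by continuity of spectral projections and elliptic regularity.
So we may assume that $\aabs{N\Pi T}\leq1/4$ for all~$g$ near~$g_0$.
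Now
\[
\Gamma(Q-G\Pi T)=\Sigma\big(1+(1-\Pi)T-N\Pi T\big).
\]
The operator in parentheses on the right has an inverse of norm at most two.
Apply this inverse to~$\iota\psi$, and then apply $Q-G\Pi T$.
\end{proof}

\section{Isospectral conformal factors}
\label{sec:quad}

In this section $u>0$ is a smooth function on~$B$, not necessarily radial, such that $\tilde g=u^4g$ has the same Neumann spectrum as~$g$.
We write $f=u-1$ and assume that $\eps=\aabs{f}_{H^1(B)}\leq1$.
Integrals and gradients are taken with respect to~$g$.

\subsection{Heat invariants}

The Neumann heat trace of a compact three-manifold is~\cite{BG}
\[
(4\pi t)^{-3/2}\Big(\mathrm{Vol}+\frac{\sqrt{\pi t}}2\,\mathrm{Area}+\frac t6\Big(\int R+2\int_\partial H\Big)+O(t^{3/2})\Big).
\]
Here~$R$ is the scalar curvature and~$H$ is the sum of the principal curvatures, equal to~$2$ for the Euclidean unit ball.
For~$\tilde g$ the action $\int R+2\int_\partial H$ equals
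\begin{equation}
\label{eq:action}
\int_B(8\abs{\nabla u}^2+Ru^2)+2\int_{\partial B}Hu^2,
\end{equation}
where~$R$ and~$H$ are those of~$g$.
The volume is $\int_Bu^6$ and the area is $\int_{\partial B}u^4$.
These agree with their values at $u=1$.
As~$H^1(B)$ embeds in~$L^6(B)$ and in~$L^4(\partial B)$, we get
\begin{equation}
\label{eq:means}
\int_Bf=-\frac52\int_Bf^2+O(\eps^3),\qquad
\int_{\partial B}f=-\frac32\int_{\partial B}f^2+O(\eps^3).
\end{equation}

\subsection{The quadratic estimate}

\begin{theorem}
\label{thm:quad}
For all $h\in Y$ we have $\abs{\int_Bf\,\Gamma h}\leq C\aabs{h}_Y\eps^2$.
The constant does not depend on~$u$.
\end{theorem}

\begin{remark}
This is not a consequence of Taylor's formula.
A factor close to one in~$H^1$ may nearly disconnect a small part of the ball, and this creates new small eigenvalues.
Step~3 below uses isospectrality to exclude them.
\end{remark}

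\begin{proof}[Proof of theorem~\ref{thm:quad}]
Let $\Lambda\geq1$ and $\tau=\Lambda^3\eps^2$.
For~$\theta$ as in lemma~\ref{lma:local} put
\[
I(\theta)=\Lambda^{-2}\int_Bf\,\Gamma[\theta(\cdot/\Lambda)].
\]
We will prove that
\begin{equation}
\label{eq:goal}
\abs{I(\theta)}\leq C\tau\qquad\text{if }\supp\theta\subset[-1,1].
\end{equation}
By~\eqref{eq:symbol} we can write $h=\sum_\Lambda\Lambda^{-11/2}\theta_\Lambda(\cdot/\Lambda)$ over $\Lambda=1,2,4,\dots$, with~$\theta_\Lambda$ even, supported in $[-1,1]$ and $\aabs{\theta_\Lambda}_{C^3}\leq C\aabs{h}_Y$.
Then~\eqref{eq:goal} gives the theorem, since $\sum_\Lambda\Lambda^{-1/2}<\infty$.

\emph{Step 1: a first bound.}
Only the spherical mean~$\bar f(x)$ of~$f$ at depth~$x$ enters~$I(\theta)$.
By~\eqref{eq:means} and the Cauchy--Schwarz inequality, $\abs{\bar f(x)}\leq C(\eps^2+\eps\sqrt x)$ for $x\leq1/2$.
Also $\int_Bf=O(\eps^2)$.
Lemma~\ref{lma:local} therefore gives
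\begin{equation}
\label{eq:first}
\abs{I(\theta)}\leq C\Lambda^3(\eps^2+\Lambda^{-3/2}\eps)=C(\tau+\sqrt\tau).
\end{equation}
It remains to prove~\eqref{eq:goal} when~$\tau$ is small.

\emph{Step 2: quasimodes.}
Let~$\tilde L$ be the nonnegative Neumann Laplacian of~$\tilde g$.
Its form is $\tilde q(v,w)=\int u^2\nabla v\cdot\nabla w$, and $\jap{\cdot,\cdot}$ and $\aabs{\cdot}$ now refer to $L^2(\tilde g)$.
Fix $\eta\in C_c^\infty(1/2,2)$ with $0\leq\eta\leq1$ and $\eta=1$ near one, and put $\mu(u)=\eta(u)u^{-3}$.
Multiplication by~$\mu(u)$ is a contraction $J\colon L^2(g)\to L^2(\tilde g)$.
For the indices with $k_j\leq2\Lambda$ put $w_j=Je_j$ and
\[
\delta_j=\int_B(f^2+\abs{\nabla f}^2)(e_j^2+\Lambda^{-2}\abs{\nabla e_j}^2).
\]
Sums over~$j$ below run over these indices.
By~\eqref{eq:weyl} we have $\sum_j\delta_j\leq C\tau$.
We claim that
\begin{gather}
\label{eq:q1}
\aabs{w_j}^2=1+O(\delta_j),\qquad
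\tilde q(w_j,w_j)=\lambda_j+2\int_Bf\Gamma_j+O(\Lambda^2\delta_j),\\
\label{eq:q2}
\abs{\tilde q(w_j,w)-\lambda_j\jap{w_j,w}}^2\leq C\Lambda^2\delta_j\big(\tilde q(w,w)+\Lambda^2\aabs{w}^2\big)
\end{gather}
for all $w\in H^1(B)$.

Uniformly for $u>0$ we have $\eta^2=1+O(f^2)$, $u^2\mu^2=1-4f+O(f^2)$ and $2u^2\mu\mu'=-6+O(\abs{f})$.
This gives the first formula and
\[
\tilde q(w_j,w_j)=\lambda_j-4\int f\abs{\nabla e_j}^2-6\int e_j\nabla e_j\cdot\nabla f+O(\Lambda^2\delta_j).
\]
Testing the equation of~$e_j$ with~$fe_j$ turns this into the second formula of~\eqref{eq:q1}.
Testing it with $\eta(u)w$ shows that $\tilde q(w_j,w)-\lambda_j\jap{w_j,w}$ equals
\begin{multline*}
\int\big((u^2\mu-\eta)\nabla e_j+u^2\mu'e_j\nabla f\big)\cdot\nabla w\\
-\int\big(\eta'\nabla f\cdot\nabla e_j+\lambda_j(u^6\mu-\eta)e_j\big)w.
\end{multline*}
Both $u^2\mu-\eta$ and $u^6\mu-\eta$ are $O(\abs{f})$, and the integrands vanish unless $1/2<u<2$.
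So~\eqref{eq:q2} follows from the Cauchy--Schwarz inequality.

Let~$\nu_j$ be the spectral measure of~$w_j$ for~$\tilde L$.
By duality, \eqref{eq:q2} says that
\begin{equation}
\label{eq:variance}
\int\frac{(\lambda-\lambda_j)^2}{\Lambda^2(\lambda+\Lambda^2)}\der\nu_j(\lambda)\leq C\delta_j.
\end{equation}
For~$\theta$ as in lemma~\ref{lma:local} put $\varphi(\lambda)=-\Lambda^{-2}\int_\lambda^\infty\theta(\sqrt s/\Lambda)\der s$.
This function vanishes for $\lambda\geq4\Lambda^2$, and $\abs{\varphi^{(n)}}\leq C\Lambda^{-2n}$ for $n\leq2$.
Both $\abs{\varphi(\lambda)-\varphi(\lambda_j)}^2$ and the remainder of the first order Taylor expansion of~$\varphi$ at~$\lambda_j$ are bounded by a constant times the integrand in~\eqref{eq:variance}.
With~\eqref{eq:q1} this gives
\begin{gather}
\label{eq:almost}
\aabs{\varphi(\tilde L)w_j-\varphi(\lambda_j)w_j}^2\leq C\delta_j,\\
\notag
\jap{\varphi(\tilde L)w_j,w_j}=\varphi(\lambda_j)+2\varphi'(\lambda_j)\int_Bf\Gamma_j+O(\delta_j).
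\end{gather}

Let $P=\sum_j\jap{\cdot,w_j}w_j$ and $D=1-P$.
Since~$J$ is a contraction, $0\leq D\leq1$.
Isospectrality gives $\tr\varphi(\tilde L)=\sum_j\varphi(\lambda_j)$.
Summing the last display over~$j$, we find
\begin{equation}
\label{eq:trace}
\tr(\varphi(\tilde L)D)=-2I(\theta)+O(\tau).
\end{equation}

\emph{Step 3: the quasimodes are almost complete.}
Choose one~$\varphi$ of this form with $0\leq\varphi\leq1$ and $\varphi=1$ on $[0,\Lambda^2]$.
This requires only a fixed multiple of an admissible~$\theta$.
Put $F=\varphi(\tilde L)$.
By~\eqref{eq:first} and~\eqref{eq:trace}, for small~$\tau$,
\[
\aabs{D^{1/2}FD^{1/2}}\leq\tr(FD)\leq\tfrac12 .
\]
Let~$\tilde\Pi$ be the spectral projection of~$\tilde L$ on $[0,\Lambda^2]$.
Since $F\tilde\Pi=\tilde\Pi$,
\[
D^{1/2}\tilde\Pi=(D^{1/2}FD^{1/2})D^{1/2}\tilde\Pi+D^{1/2}FP\tilde\Pi .
\]
Taking Hilbert--Schmidt norms and using $\aabs{J}\leq1$, we obtain
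\[
\tr(\tilde\Pi D)=\aabs{D^{1/2}\tilde\Pi}_{HS}^2\leq4\sum_j\aabs{D^{1/2}Fw_j}^2 .
\]
Now $\aabs{D^{1/2}w_j}^2\leq\aabs{w_j}^2-\aabs{w_j}^4\leq C\delta_j$.
Together with~\eqref{eq:almost} this gives $\tr(\tilde\Pi D)\leq C\tau$.

Finally, take any~$\theta$ as in~\eqref{eq:goal}.
Its function~$\varphi$ is bounded and supported in $[0,\Lambda^2]$, so $\abs{\tr(\varphi(\tilde L)D)}\leq C\tr(\tilde\Pi D)$.
Then~\eqref{eq:trace} gives~\eqref{eq:goal}.
\end{proof}

\section{The inverse spectral problem}
\label{sec:main}

By a M\"obius transformation we mean a conformal diffeomorphism~$\Phi$ of~$B$.
Its conformal factor is denoted by~$\abs{\Phi'}$.

\begin{theorem}
\label{thm:main}
Let $\kappa\in[0,1)$ satisfy the separation condition; this includes $\kappa=0$ and excludes at most countably many values.
There is a neighbourhood~$\mathcal U$ of $c_\kappa=1-\kappa\abs{p}^2$ in~$C^\infty(B)$ with the following property.
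Suppose that $c\in\mathcal U$ is radial, that $\tilde c\in C^\infty(B)$ is any positive function, and that $\spec(\tilde c)=\spec(c)$.
Then
\[
\tilde c^{-2}e=\Phi^*(c^{-2}e)
\]
for a M\"obius transformation~$\Phi$ of~$B$.
\end{theorem}

\begin{remark}
Isometric metrics are isospectral, so~$\Phi$ cannot be avoided.
If~$\tilde c$ is constant on~$\partial B$, then~$\Phi$ is orthogonal and $\tilde c=c$.
\end{remark}

\begin{remark}
The ratio $c_\kappa(0)/c_\kappa|_{\partial B}$ can be arbitrarily large, but the neighbourhood~$\mathcal U$ is not explicit.
We do not know whether the conclusion holds for every smooth radial speed satisfying the Herglotz condition.
Dimension three is used in particular in~\eqref{eq:first}, where the linear term is exactly the square root of the quadratic one.
\end{remark}

We need two facts about the action before giving the proof.

\subsection{The variational problem}

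The volume, area and action of the metric~$w^4e$ are the Euclidean integrals
\begin{equation}
\label{eq:three}
\int_Bw^6,\qquad\int_{\partial B}w^4,\qquad8\int_B\abs{\nabla w}^2+4\int_{\partial B}w^2.
\end{equation}
They are invariant under $w\mapsto w^\Phi=\abs{\Phi'}^{1/2}w\circ\Phi$.
Put $w_\kappa=c_\kappa^{-1/2}$.

\begin{lemma}[\cite{Ho,N}]
\label{lma:compact}
If $w_n\in H^1(B)$ are nonnegative and their three quantities~\eqref{eq:three} converge to those of~$w_\kappa$, then $w_n^{\Phi_n}\to w_\kappa$ in~$H^1(B)$ for suitable M\"obius transformations~$\Phi_n$.
\end{lemma}

The sources work on a half-space, where the action is eight times the Dirichlet integral.
For $\kappa=0$ the lemma is the stability~\cite{Ho} of the sharp trace inequality of Escobar and Beckner~\cite{E,B}, and the volume is not needed.
For $\kappa>0$ the functions~$w_\kappa^\Phi$ are exactly the nonnegative minimizers of the action at their volume and area~\cite{CL,MN}.
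Neumayer~\cite[Theorem~1.1]{N} proved that minimizing sequences approach the set of minimizers in the energy norm.

Our sequence meets the two constraints only in the limit, but an $o(1)$ change in~$H^1$ makes them exact.
Multiply~$w_n$ by $1-s_n$, with $s_n\to0$ slowly.
Add a sufficiently concentrated boundary bump of norm $O(s_n^{1/4})$ to restore the area; this adds only $o(s_n)$ to the volume.
Then add an interior bump of norm $O(s_n^{1/6})$ to restore the volume.

The second fact is the nondegeneracy of the minimum.
It also underlies the stability estimates of~\cite{Ho,FLZ}.

\begin{lemma}
\label{lma:hessian}
With respect to~$g_0$ let
\[
\mathcal Q(f)=\int_B(\abs{\nabla f}^2+3\beta^2f^2)-\frac{a_0'(1)}{a_0(1)}\int_{\partial B}f^2 .
\]
Then for all $f\in H^1(B)$
\[
\mathcal Q(f)\geq C^{-1}\aabs{f}_{H^1}^2-C\Big|\int_{\partial B}f\Big|^2-C\Big|\int_{\partial B}f\omega\Big|^2 .
\]
\end{lemma}

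\begin{proof}
The Dirichlet-to-Neumann map of $-\Delta+3\beta^2$ acts on spherical harmonics of degree~$\ell$ by a number~$\sigma_\ell$.
By the Dirichlet principle these numbers increase strictly with~$\ell$.
The components of $a_0(r)\omega$ solve the equation, so $\sigma_1=a_0'(1)/a_0(1)$.
If the trace of~$f$ has no components of degree zero or one, then
\[
\mathcal Q(f)\geq\Big(1-\frac{\sigma_1}{\sigma_2}\Big)\int_B(\abs{\nabla f}^2+3\beta^2f^2),
\]
and the Poincar\'e inequality gives the claim.
In general, subtract fixed extensions of these components.
\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of theorem~\ref{thm:main}]
Suppose that the theorem fails.
Then there are radial speeds $c_n\to c_\kappa$ in~$C^\infty$ and speeds~$\tilde c_n$ with $\spec(\tilde c_n)=\spec(c_n)$ that are not M\"obius equivalent to~$c_n$.
By Hersch's lemma~\cite{He} we may apply a M\"obius transformation so that the boundary area measure of~$\tilde c_n$ has its barycentre at the origin:
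\begin{equation}
\label{eq:balanced}
\int_{S^2}\omega\,\tilde c_n(\omega)^{-2}\der\omega=0.
\end{equation}

We first show that $w_n=\tilde c_n^{-1/2}$ tends to~$w_\kappa$ in~$H^1$ along a subsequence.
The quantities~\eqref{eq:three} are heat invariants, so lemma~\ref{lma:compact} applies.
The area measures of~$w_n^{\Phi_n}$ converge in total variation to a uniform measure on~$S^2$.
By~\eqref{eq:balanced}, the barycentre of the image of the uniform measure under~$\Phi_n$ tends to zero.
This barycentre is a continuous function of~$\Phi_n(0)$.
It vanishes only at the origin, and it approaches~$\partial B$ when~$\Phi_n(0)$ does.
Hence $\Phi_n(0)\to0$, a subsequence of~$\Phi_n$ converges smoothly to an orthogonal map, and $w_n\to w_\kappa$.

We drop the index~$n$ and scale both metrics by the constant of section~\ref{sec:grad}.
They become~$g$ and~$u^4g$, where $u=1+f=(c/\tilde c)^{1/2}$.
We have $g\to g_0$ and $0<\eps=\aabs{f}_{H^1}\to0$.
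Condition~\eqref{eq:balanced} reads $\int_{\partial B}u^4\omega=0$.
With~\eqref{eq:means} it gives
\begin{equation}
\label{eq:low}
\int_{\partial B}f=O(\eps^2),\qquad\int_{\partial B}f\omega=O(\eps^2).
\end{equation}

The two metrics have the same action, and~$H$ is constant on~$\partial B$.
So~\eqref{eq:action} gives
\[
8\int_B\abs{\nabla f}^2+\int_BR(2f+f^2)+2H\int_{\partial B}(2f+f^2)=0.
\]
Write $R=-6\beta^2+\psi$.
The function~$\psi$ is radial and tends to zero in~$C^\infty$, while $H\to2a_0'(1)/a_0(1)$.
Substituting~\eqref{eq:means}, we get
\[
8\mathcal Q(f)=-2\int_B\psi f+o(\eps^2).
\]
By theorem~\ref{thm:onto} we have $\psi=\Gamma h$ with $\aabs{h}_Y\to0$.
Theorem~\ref{thm:quad} then gives $\int_B\psi f=o(\eps^2)$, and so $\mathcal Q(f)=o(\eps^2)$.
But lemma~\ref{lma:hessian} and~\eqref{eq:low} give $\mathcal Q(f)\geq C^{-1}\eps^2-O(\eps^4)$.
This is impossible for large~$n$, since $\eps>0$.
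\end{proof}

\end{document}
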